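\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb}

\newtheorem{teo}{Theorem}[section]
\newtheorem{cor}[teo]{Corollary}
\newtheorem{lem}[teo]{Lemma}
\newtheorem{prop}[teo]{Proposition}
\newtheorem{conj}[teo]{Conjecture}

\def\C{\mathbb C}
\def\EE{\mathbb E}
\def\HH{\mathbb H}
\def\OO{\mathcal O}
\def\m{\mathfrak m}
\def\bb{\mathfrak b}
\def\cE{\mathcal E}
\def\cF{\mathcal F}
\def\cG{\mathcal G}
\def\cH{\mathcal H}
\def\cK{\mathcal K}
\def\cL{\mathcal L}
\def\cN{\mathcal N}
\def\cV{\mathcal V}
\def\cZ{\mathcal Z}
\def\gr{\operatorname{gr}}
\def\coker{\operatorname{coker}}

\begin{document}

\title[The Geometric Genus and the Polar Multiplicities of an ICIS]
{The Geometric Genus and the Polar Multiplicities of a Three-Dimensional ICIS}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{isolated complete intersection singularity, geometric genus, polar
multiplicity, relative Bruce-Roberts number, logarithmic characteristic variety}
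\subjclass[2020]{Primary 32S25; Secondary 14B05, 32S50, 13A35}

\begin{abstract}
Let $(X,0)$ be an ICIS of dimension three and codimension $r$, with general
hyperplane section $X_2$ and polar multiplicities $m_i$. We show that
$24p_g(X)+12p_g(X_2)\le\frac{3r}{r+2}m_3-m_2$, where $p_g$ is the geometric genus.
Equality holds for every homogeneous ICIS whose equations have the same degree.
A Yau type inequality of this kind was known only for hypersurfaces. We deduce a
sharp lower bound for the relative Bruce-Roberts number of a function on $(X,0)$.
Together with a companion estimate, it also gives the corrected Durfee inequality
of Kerner and N\'emethi in dimension three.
\end{abstract}

\maketitle

\section{Introduction}

A basic analytic invariant of an isolated complete intersection singularity (ICIS)
$(X,0)\subset(\C^{n+r},0)$ of dimension $n$ is its geometric genus
$p_g(X)=\dim_\C\omega_X/\pi_*\omega_Y$, where $\pi:Y\to X$ is a resolution.

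Let $X_d$ be a general linear section of dimension $d$ and $\mu_d$ its Milnor
number. The polar multiplicities of $(X,0)$ are the multiplicity $m_0=\mu_0+1$ and
$$m_d=\mu_d+\mu_{d-1},\qquad d=1,\dots,n,$$
see \cite{Gaffney}. Lima-Pereira, Nu\~no-Ballesteros, Or\'efice-Okamoto and
Tomazella prove in \cite{LNOT} that the relative Bruce-Roberts number of a
function $f$, when finite, is
\begin{equation}\label{BR}
\mu_{BR}^-(f,X)=\mu(X\cap f^{-1}(0),0)+\mu(X,0)-\tau(X,0).
\end{equation}
For a general linear function this equals $m_n-\tau(X,0)$. It is natural to ask
how these numbers control $p_g$.

The question goes back to Durfee \cite{Durfee}, who conjectured $6p_g\le\mu$ for
$n=2$. Kerner and N\'emethi found that the constant must depend on the
codimension. They conjectured that $\mu\ge C_{n,r}\,p_g$ for $n\ge3$, where
$C_{n,r}$ is the limit of $\mu/p_g$ for cones defined by $r$ forms of the same
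large degree, and they proved it for homogeneous ICIS \cite{KN}. In particular,
$C_{3,r}=8(r+2)/r$. For hypersurfaces, Yau proposed a finer inequality, which is
an equality for homogeneous singularities of every degree. Du has recently
proposed a proof of Durfee's inequality for hypersurfaces by reduction modulo $p$
(see \cite[\S1.2]{LYZ}), and Liu, Yau and Zhang prove Yau's inequality in
\cite{LYZ}. For hypersurfaces of dimension three they obtain
$$24p_g(X)+12p_g(X_2)\le\mu_3+m_0-1-2\delta(X_1).$$

In this paper we find the corresponding inequality in any codimension. Our main
result is that every ICIS of dimension three and codimension $r$ satisfies
\begin{equation}\label{A}
24\,p_g(X)+12\,p_g(X_2)\le\frac{3r}{r+2}\,m_3-m_2,
\end{equation}
with equality when $X$ is defined by $r$ forms of the same degree. If the
embedding is minimal and $r\ge2$, the same proof gives
\begin{equation}\label{B}
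24\,p_g(X)\le\frac{3r}{r+2}\,m_3-\frac{4r+2}{r+1}\,m_2+7m_1.
\end{equation}
As consequences we obtain a sharp lower bound for $\mu^-_{BR}(f,X)$ and the
inequality $\mu>C_{3,r}\,p_g$. We prove nothing in dimension $n\ge4$.

As in the work of Du and in \cite{LYZ}, we reduce modulo $p$, blow up the origin
and apply logarithmic differential operators to a simple pole along $X$. For a
hypersurface the operators of order $<p$ suffice. In codimension $r$ we need
orders up to $rp$, and two difficulties appear. First, the symbols only give a
truncation of the Rees algebra of the Jacobian module. We control it with initial
ideals and convexity, in the spirit of \cite{LM}. Second, the filtration by order
acquires a large torsion. We control it with a duality on the hyperplane section
(Proposition \ref{moment}), which is the central point of the paper. We also use
a theorem of Ginsburg \cite{Ginsburg} and an argument of Hara \cite{Hara}.

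\section{The Polar Multiplicities}

From now on $(X,0)$ is a singular ICIS of dimension three, determined by
$\phi=(\phi_1,\dots,\phi_r):(\C^N,0)\to(\C^r,0)$, with $N=r+3$. Since $3r/(r+2)$
increases with $r$, we may assume that $\phi_j\in\m^2$. By finite determinacy we
take the $\phi_j$ to be polynomials, and we work over the algebraic local ring at
the origin. The linear coordinates are general and $X_2=X\cap\{x_N=0\}$. We write
$\ell$ for length and put $e_d=m_d/\binom{r+d-1}{d}$.

The Jacobian module is the submodule of $\OO_X^r=\OO_X[y_1,\dots,y_r]_1$ generated
by
$$\xi_i=\sum_{j=1}^r\frac{\partial\phi_j}{\partial x_i}\,y_j,\qquad i=1,\dots,N.$$
Let $B$ be the blow-up of the origin of $\C^N$ and $E$ the exceptional divisor.
Let $\nu:Y\to B$ be induced by a projective resolution of $X$, isomorphic outside
the origin, such that $D=\nu^*E$ has simple normal crossing support and the
$\xi_i$ generate a locally free subsheaf $\cN\subset\OO_Y^r$. We write $\cE(s)$ for
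the twist of a sheaf by $-sE$ or by $-sD$. The strict transform of $X_d$ in $Y$ is
$Y_d$.

Let $\cE$ be a coherent sheaf on $B$ or on $Y$ which is identified, outside the
origin, with a maximal Cohen-Macaulay module $M$ over a thickening of $X$ or of
$X_2$. We allow $M=0$. There is a map $\iota:H^0(\cE)\to M$ and we define
$$q(\cE)=\ell(\coker\iota)-\ell(\ker\iota)+h^1(\cE)-h^2(\cE).$$
This number is additive on exact sequences which induce exact sequences of the
modules $M$. For a complex we take the alternating sum over its cohomology sheaves.

The number $m_d$ is the Buchsbaum-Rim multiplicity of the Jacobian module
restricted to $X_d$ (see \cite{Gaffney,KT}). Hence, by Riemann-Roch, for $d=2,3$,
\begin{equation}\label{RR}
q\big(S^k\cN(s)|_{Y_d}\big)=\binom{k+r-1}{r-1}\sum_{j=0}^d
\frac{e_j\,k^js^{d-j}}{j!\,(d-j)!}+O\big((k+|s|)^{r+d-2}\big).
\end{equation}
For $s=0$ the higher cohomology is absorbed in the error term, because $\cN$ is
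globally generated. On $Y_2$ we have
$q=-\operatorname{ch}_2+\frac12c_1K_{Y_2}$, in terms of local Chern classes. If
$z_1,\dots,z_r$ are the Chern roots of $\cN|_{Y_2}$ and $h=-D$, then
\begin{equation}\label{roots}
m_2=-\sum_{i\le j}z_iz_j,\qquad m_1=-h\sum_iz_i,\qquad m_0=-h^2.
\end{equation}

\begin{lem}\label{negative}
We have $e_0\le e_1\le e_2$. For $0\le\sigma\le k$, the colength of
$H^0(S^k\cN(-\sigma))$ in $\OO_X[y]_k$ is at most
$$\frac16\binom{k+r-1}{r-1}\big(e_3k^3-3e_2k^2\sigma+3e_1k\sigma^2\big)+O(k^{r+1}).$$
\end{lem}

\begin{proof}
The number $m_1$ is the colength on $X_1$ of a general maximal minor of $d\phi$.
This minor lies in $\m^r$, so $e_1\ge e_0$. On $Y_2$ we have $q\ge0$ for vector
bundles. Thus the quadratic form in \eqref{RR} is semipositive and
$e_0e_2\ge e_1^2$.

Let $c_d(s)$ be the colength of $H^0(Y_d,S^k\cN(s))$ and let $n_k$ be the rank of
$S^k\cN$. Since $H^0(S^k\cN(s-1))=H^0(S^k\cN(s)):x_N$, we have
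$c_3(s)-c_3(s-1)\ge c_2(s)$. On $Y_2$, general sections give a map
$\OO^{n_k}\to S^k\cN$ whose cokernel has affine support. Hence, for $0\le u\le k$,
$$h^1(S^k\cN(-u))\le n_kh^1(\OO(-u))=n_k\big(m_0u^2/2+O(k)\big).$$
By \eqref{RR}, $c_2(-u)\ge n_k(e_2k^2/2-e_1ku)-O(k^r)$. We conclude by summing
over $0\le u<\sigma$.
\end{proof}

We put $|a|=\sum a_i$ and $\Delta=\{a\in\mathbb R^r_{>0};\ |a|=1\}$.

\begin{lem}\label{convex}
Let $\varphi$ be a bounded convex function on $\Delta$ and let $u>1/r$. The mean
of $\varphi$ on $\Delta_u=\Delta\cap[0,u]^r$ is at most its mean on $\Delta$.
\end{lem}

\begin{proof}
We may assume that $r\ge2$. Let $\Pi_{ij}\varphi(a)$ be the mean of $\varphi$ on
the segment of $\Delta$ through $a$ along which only $a_i$ and $a_j$ vary. It is
an average of compositions of $\varphi$ with linear maps, so it is convex. The set
$\Delta_u$ meets each such segment in a concentric segment, or not at all. Hence
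$\int_{\Delta_u}\varphi\le\int_{\Delta_u}\Pi_{ij}\varphi$.

Let $\Pi$ be the average of the $\Pi_{ij}$. By induction,
$\int_{\Delta_u}\varphi\le\int_{\Delta_u}\Pi^n\varphi$ for all $n$. The $\Pi_{ij}$
are orthogonal projections of $L^2(\Delta)$ whose common fixed vectors are the
constants. So $\Pi^n\varphi$ converges to the mean of $\varphi$ on $\Delta$.
\end{proof}

We now fix our conventions for reduction modulo $p$. All the data are spread out
over a finitely generated subring of $\C$. We localize this ring whenever we need
generic freeness of finitely many coherent modules, possibly over polynomial or
Rees algebras. We then pass to a geometric fibre of large characteristic $p$ and
keep the same notation. The coefficients of the general linear change of
coordinates are taken to be independent transcendentals, and we choose the fibre
so that they remain so. Constants in $O(\cdot)$ do not depend on $p$.

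In characteristic $p$, let $T^k$ be the functor $S^k$ modulo the ideal of $p$-th
powers. Thus $T^k\OO_X^r$ has the basis $y^a$, with $|a|=k$ and $0\le a_i<p$. We
denote by $\rho_n$ the sum of $n$ independent random variables, uniform on
$[0,1]$, and by $\EE$ the expectation. We note that $\EE\rho_r^3=r^2(r+1)/8$.

\begin{prop}\label{share}
Fix $0\le\epsilon\le1$, $\eta>0$ and an integer $C\ge0$. Put
$M_k=H^0(S^k\cN(-\lfloor\epsilon k\rfloor))$. For $p\gg0$,
$$\sum_k\ell\big(\coker(\m^CM_k\to T^k\OO_X^r)\big)\le
\Big(\frac{\EE\rho_r^3}{6}\,(e_3-3\epsilon e_2+3\epsilon^2e_1)+\eta\Big)p^N.$$
\end{prop}

\begin{proof}
We begin in characteristic zero and fix a monomial order. For $a\ne0$, let
$\bb_a$ be the ideal of those $g\in\m$ such that $M_{|a|}$ contains an element
$gy^a+(\text{lower monomials})$. Then $\bb_a\bb_{a'}\subset\bb_{a+a'}$ and
$\bb_a\supset\m^{C_0|a|}$ for some $C_0$. By \cite[Theorem 3.8]{LM},
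$$\varphi(a):=\lim_{n\to\infty}\frac{\ell(\OO_X/\bb_{na})}{n^3}
=\lim_{n\to\infty}\frac{e(\bb_{na})}{6n^3}.$$
The Minkowski inequality $e(\mathfrak a\bb)^{1/3}\le e(\mathfrak a)^{1/3}+e(\bb)^{1/3}$
of \cite{RS} shows that $\varphi^{1/3}$ is subadditive. So $\varphi$ extends to a
convex function on $\mathbb R^r_{>0}$, homogeneous of degree three and bounded on
$\Delta$. In what follows we may discard the $a$ whose direction is close to the
boundary of $\Delta$, since their contribution is arbitrarily small.

Let $\theta>0$ be small. Every large $a$ satisfies $a+a'=n\alpha$ with
$a'\in\mathbb N^r$, $|a'|\le\theta|a|$ and $\alpha$ in a fixed finite set. We have
$\bb_{n\alpha}\supset x_N^{C_0|a'|}\bb_a+\m^{C_0n|\alpha|}$, hence
$$\ell(\OO_X/\bb_{n\alpha})\le\ell(\OO_X/\bb_a)+O(\theta|a|^3).$$
We sum over $|a|=k$, apply Lemma \ref{negative} and let $k\to\infty$ and
$\theta\to0$. It follows that the mean of $\varphi$ on $\Delta$ is at most
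$(e_3-3\epsilon e_2+3\epsilon^2e_1)/6$. By Lemma \ref{convex},
$$\int_{[0,1]^r}\varphi\le\frac{\EE\rho_r^3}{6}\,(e_3-3\epsilon e_2+3\epsilon^2e_1).$$

Now choose a finite set of $\alpha$ with
$e(\bb_\alpha)/6\le\varphi(\alpha)+\theta|\alpha|^3$, such that every large $a$ is
$n\alpha+a'$ with $a'\in\mathbb N^r$ and $|a'|\le\theta|a|$. We spread out finitely
many sections whose leading coefficients generate these $\bb_\alpha$. In
characteristic $p$, the leading coefficients of $\m^CM_{|a|}$ at $y^a$ then contain
$\bb_\alpha^n\m^{C+C_0|a'|}$. By generic freeness this ideal has the same colength
as in characteristic zero, which is at most $\varphi(n\alpha)+O(\theta|a|^3)$. A
leading monomial with all $a_i<p$ is still leading in $T^k\OO_X^r$. We conclude by
summing over these $a$, with $\theta$ small enough.
\end{proof}

\section{The Logarithmic Characteristic Variety}

Let $\omega$ be the residue generator of $\omega_X$ and put
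$\Omega^i=\Omega_Y^i(\log D_{\rm red})(-D_{\rm red})$. We choose a divisor $A$
supported on $D$, ample over $X$, such that $R^j\nu_*\Omega^i(A)=0$ for all $i$ and
all $j>0$. We define a fractional ideal $L$ by $L\omega=\omega_Y(A)$ and put
$\cF=\nu_*L$.

If $t$ is a coordinate $x_j$ which defines $E$ locally, then the $t\partial_i$ are a
basis of the vector fields on $B$ tangent to $E$. Let $u=[1/\phi_1\cdots\phi_r]$ be
the class of the simple pole in the local cohomology of $\OO_{\C^N}$ along $X$.
Inside the direct image of this local cohomology from $B\setminus E$ to $B$, we
consider
$$F_k\cH=\sum_{|\alpha|\le k}\OO_B(|\alpha|)\,\partial^\alpha(\cF u),
\qquad\cH=\bigcup_kF_k\cH.$$
We write $\gr_k\cH=\cG_k(k)$. Then $\cG=\bigoplus\cG_k$ is a graded quotient of
$\cF[\xi_1,\dots,\xi_N]$. Outside $E$ it is $\OO_X[y]$, and there is a map
$\cG\to\nu_*(L\otimes S\cN)$.

We use the following theorem of Ginsburg (\cite[Appendix]{Ginsburg}, see also
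\cite{WZ}). \emph{Let $\mathcal M$ be a regular holonomic $\mathcal D_B$-module with
$\mathcal M=\mathcal M(*E)$. Let $\cH\subset\mathcal M$ be a coherent module over the
logarithmic differential operators which coincides with $\mathcal M$ outside $E$.
Then the characteristic variety of $\cH$, in the logarithmic cotangent bundle, is
the closure of its restriction to $B\setminus E$.}

\begin{prop}\label{support}
The following statements hold.
\begin{enumerate}
\item[a)] In $B\times\mathbb P^{N-1}$, the support of $\cG/(\xi_1,\dots,\xi_{r+1})$
has finitely many points over $E$. It has no point over the strict transform of
$\{x_N=0\}$.
\item[b)] At the generic point of each component of $\nu(D)$ we have
$$\cG=\cF[\xi_1,\dots,\xi_r]=\nu_*(L\otimes S\cN).$$
\item[c)] Let $\cL_j=(\cG/(\xi_1,\dots,\xi_r))_j$, $j\ge1$. The support of $\cL_j$
meets $E$ in dimension at most one. Uniformly in $j\ge1$ and $\sigma\ge0$, also
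after reduction modulo $p$,
$$h^1(\cL_j(-\sigma))\le m_1\sigma^2/2+O(\sigma+1),\qquad h^1(\cF(-\sigma))=O(1).$$
\end{enumerate}
\end{prop}

\begin{proof}
a) By Ginsburg's theorem, the support of $\cG$ is the closure of the projectivized
conormal bundle of $X\setminus\{0\}$. Its part over $E$ has dimension $r+1$. The
group $GL_N$ has two orbits in $E\times\mathbb P^{N-1}$. In each of them the
equations $\xi_1=\dots=\xi_{r+1}=0$ have codimension $r+1$, and together with
$x_N=0$ they have codimension $r+2$. We apply Kleiman's transversality theorem.

b) Over such a point $\nu$ is finite and $\xi_1,\dots,\xi_r$ is a basis of $\cN$. So
for $l>r$ there are $c_i\in\nu_*\OO_Y$ such that
$\vartheta=\partial_l-\sum_{i\le r}c_i\partial_i$ is tangent to $X$. The forms $dt/t$
and $d(x_j/t)$ generate the logarithmic forms of $Y$ there, so $t\vartheta$ is a
logarithmic vector field. For $g\in\cF$,
$$t\partial_l(gu)-\sum_{i\le r}t\partial_i(c_igu)
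=\frac{t\operatorname{Lie}_\vartheta(g\omega)}{\omega}\,u\in\cF u.$$
Hence $\cF[\xi_1,\dots,\xi_r]\to\cG$ is onto. It is injective because the source is
torsion free and the map is generically an isomorphism.

c) The first claim follows from b). Outside $E$, the sheaf $\cL_j$ has generic rank
one on the reduced polar surface $\det(\partial\phi_l/\partial x_i)_{i,l\le r}=0$,
whose multiplicity is $m_1$. As in a), the projectivized support of
$\bigoplus\cL_j$ has dimension at most one over $E$.

Let $H$ be the strict transform of a further general hyperplane. Then $\cL_j|_H$
has affine support and torsion of bounded length. We have the exact sequence
$$H^0(\cL_j(s))\longrightarrow H^0(\cL_j(s)|_H)\longrightarrow H^1(\cL_j(s-1))
\longrightarrow H^1(\cL_j(s)).$$
By Serre vanishing there is $s_0$, independent of $j$, such that the last two terms
vanish for $s\ge s_0$. For $s<s_0$ the image of the first map contains the image of
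$H^0(\cL_j(s_0)|_H)$. So its cokernel has length at most $(s_0-s)m_1+O(1)$. Summing
over $s$ gives the first bound.

Finally, $H^1(X\setminus\{0\},\OO_X)=0$, so $H^1(\cF(-\sigma))$ is a quotient of
$H^1_E(\cF(-\sigma))$. For $\sigma\gg0$ this is dual to
$H^0(\mathcal Ext^{N-1}(\cF,\omega_B)(\sigma))$. The last sheaf has finite support,
because $\cF$ is torsion free of dimension three.
\end{proof}

We pass to characteristic $p$. Let $I=\langle\phi_1,\dots,\phi_r\rangle$ and
$$\Lambda=\OO_N/\langle\phi_1^p,\dots,\phi_r^p\rangle,\qquad P_k=I^{r(p-1)-k}\Lambda,$$
with $P_k=\Lambda$ for $k\ge r(p-1)$. The derivations $\partial_i$ act on $\Lambda$
and $\partial_i^p=0$. We identify $\Lambda$ with a submodule of the local cohomology
by $g\mapsto[g/(\phi_1\cdots\phi_r)^p]$, so that $u=(\phi_1\cdots\phi_r)^{p-1}$. The
map $y^a\mapsto(-1)^{|a|}a!\prod\phi_j^{p-1-a_j}$ identifies $T^k\OO_X^r$ with
$P_k/P_{k-1}$, and $\partial_i$ acts on these quotients as $\xi_i$.

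Let $F_k\cV$ and $\cV$ be the images of $F_k\cH$ and $\cH$ in the direct image of
$\Lambda$ from $B\setminus E$. Outside $E$ we have $F_k\cV=P_k$. We write
$\gr_k\cV=\cE_k(k)$. Then $\bigoplus\cE_k$ is a quotient of
$\cG/(\xi_1^p,\dots,\xi_N^p)$, and $\cE_k$ is $T^k\OO_X^r$ outside $E$.

\begin{prop}\label{pieces}
For $0\le\epsilon\le1$, $\eta>0$ and $p\gg0$,
$$p^{-N}\sum_kq\big(\cE_k(-\lfloor\epsilon k\rfloor)\big)\le
\frac{\EE\rho_r^3}{6}\,(e_3-3\epsilon e_2+3\epsilon^2e_1)
+\frac{\epsilon^2m_1}{2}\,\EE\rho_{r+1}^2+\eta.$$
\end{prop}

\begin{proof}
We have $q\le\ell(\coker\iota)+h^1$. The coherent $\OO_B[\xi]$-modules $\cG$ and
$\nu_*S\cN$ agree outside $E$. So this identification extends to a map
$\nu_*S\cN(C)\to\cG$ for some $C$. Hence the image of $\iota$ contains that of
$\m^CM_k$, and Proposition \ref{share} bounds the sum of the cokernels.

To bound $h^1$, consider the subsheaf $\bigoplus_b\cF\xi^b$ of $\bigoplus\cE_k$,
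where $\xi^b=\xi_1^{b_1}\cdots\xi_r^{b_r}$ and $0\le b_i<p$. By Proposition
\ref{support} c) it contributes $O(p^r)$. The quotient has a filtration whose
pieces are quotients of
$$\xi^b\big(\cG/(\xi_1,\dots,\xi_r,\xi_{r+1}^p)\big)_j,\qquad j\ge1.$$
By Proposition \ref{support} a), there is $j_0$ such that these pieces have affine
support for $j\ge p+j_0$. The other pieces are quotients of $\cL_j$, and $H^1$ is
right exact on sheaves whose support meets $E$ in dimension at most one. Therefore
the sum of the $h^1$ is at most
$$\sum_b\sum_{j<p+j_0}\frac{m_1}{2}\,\epsilon^2(|b|+j)^2+O(p^{N-1})
=\frac{\epsilon^2m_1}{2}\,\EE\rho_{r+1}^2\,p^N+O(p^{N-1}).\qedhere$$
\end{proof}

\section{The General Hyperplane Section}

Proposition \ref{pieces} bounds each graded piece of $\cV$ with its own twist. To
return to a common twist we need to know how $q$ depends on the twist.

A prime denotes restriction to $\{x_N=0\}$ or to its strict transform. Since this
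hyperplane is generic, restriction is exact on the filtered sheaves $\cH$ and
$\cV$, and $\cV'$ has no sections supported on $E$. Multiplication by $x_N$ gives
\begin{equation}\label{difference}
q(\cE_k(s))-q(\cE_k(s-1))=q(\cE_k'(s)).
\end{equation}
In this section $L$ and $\cN$ are restricted to $Y_2$. By Proposition
\ref{support} b), $\cE_k'$ and $R\nu_*(L\otimes T^k\cN)$ agree outside a finite set.
So the number
$$d_k=q\big(L\otimes T^k\cN(s)\big)-q\big(\cE_k'(s)\big)$$
does not depend on $s$. Moreover, for $s=O(p)$,
\begin{equation}\label{RRT}
q\big(L\otimes T^k\cN(s)\big)=-\frac12\sum_{|a|=k,\ 0\le a_i<p}
\Big(sh+\sum_ia_iz_i\Big)^2+O(p^r).
\end{equation}
The next result says that the $d_k$ are centred at degree at least $(r+1)p/2$.

\begin{prop}\label{moment}
We have $\sum_k|d_k|=O(p^{r+2})$ and
$$\sum_k\big(2k-(r+1)p\big)\,d_k\ge-O(p^{r+2}).$$
\end{prop}

\begin{proof}
On the hyperplane section $H^1$ is right exact. So for a fixed large $s_0$ we have
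$H^1(\cG_k'(s))=H^1(\cE_k'(s))=0$ for all $k$ and all $s\ge s_0$. The image of
$H^0(\cE_k'(s_0))$ contains $\m^{O(p)}T^k\OO^r_{X_2}$. Hence
$q(\cE_k'(s_0))\le O(p^{r+1})$ and $d_k\ge-O(p^{r+1})$. On the other hand
$\sum q(\cE_k'(k))=q(\cV')\ge0$, so $\sum d_k\le O(p^{r+2})$. This proves the first
claim. We prove the second one in four steps. Put $\kappa=p+r(p-1)$ and
$U=X_2\setminus\{0\}$.

\emph{Step 1. A Koszul complex.} The maps $\partial_i^p:\cH'(p)\to\cH'$, for
$i=1,\dots,r+1$, commute with the logarithmic operators of the hyperplane. Let
$\cK$ be their Koszul complex, placed in degrees $\le0$. It is filtered, and
$$\gr_j\cK=K(\xi_1^p,\dots,\xi_{r+1}^p;\cG')_j(j).$$
In the derived category, $K(\xi_1^p,\dots,\xi_{r+1}^p;\cG')$ is an iterated
extension of $p^{r+1}$ copies of the fixed complex
$K_0=K(\xi_1,\dots,\xi_{r+1};\cG')$. The copies are shifted in degree by $|b|$, for
$b\in\{0,\dots,p-1\}^{r+1}$. By Proposition \ref{support} a), $K_0$ is exact in large
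degree. Hence $\gr_j\cK$ is exact and $\cE_j'=0$ for $j>\kappa+O(1)$.

Again by Proposition \ref{support} a), $\xi_1,\dots,\xi_{r+1}$ generate $\cN$ on
$Y_2$. The kernel of $\OO^{r+1}\to\cN$ is $(\det\cN)^{-1}$ times the vector of signed
maximal minors. So the Koszul complex of their $p$-th powers on $L\otimes S\cN$ has
two cohomology sheaves in degree $j$, namely
$$L\otimes T^j\cN\quad\text{and}\quad
W_j=L\otimes T^{j-p}\cN\otimes(\det\cN)^{-p}.$$
The cone of $K_0\to R\nu_*K(\xi_1,\dots,\xi_{r+1};L\otimes S\cN)$ has cohomology of
finite total length. Therefore, with errors whose absolute values add up to
$O(p^{r+1})$,
\begin{equation}\label{koszul}
q(\gr_j\cV'(-\kappa))-q(\gr_j\cK(-\kappa))=q(W_j(j-\kappa))-d_j.
\end{equation}

Near a point of $U$ we can take the $\phi_l$ as part of a coordinate system. There
$\cH'$ is free over the polynomial ring in the $\partial_{\phi_l}^p$, with quotient
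$\Lambda'$, and $\partial_i^p$ acts as
$\sum_l(\partial_i\phi_l)^p\partial_{\phi_l}^p$. So on $U$ the complex $\cK$ has
cohomology $\Lambda'$ in degrees $0$ and $-1$, and no other. In degree $-1$ the
identification is given by the $p$-th powers of the minors. It commutes with the
derivations and sends $F_k$ to $P'_{k-p}$.

Let $\cZ$ be the kernel of the filtered surjection $\cK\to\cV'$. The sheaves
$\cH^0(F_k\cZ)$ have finite support, so $\HH^1(F_k\cZ(-\kappa))=0$. Restriction to
$U$ gives a map
$$\HH^0(\cZ(-\kappa))\longrightarrow H^1(U,\Lambda')=H^2_\m(\Lambda').$$
Let $Z$ be its image, and let $Z_k$ be the image of $Z$ in
$H^2_\m(\Lambda'/P'_{k-p})$. By the vanishing above, $Z_k$ is also the image of
$\HH^0((\cZ/F_k)(-\kappa))$.

\emph{Step 2. A lower bound for $\ell(Z_k)$.} The sequence of cohomology with
supports in $E$ gives
$$-q\big((\cZ/F_k)(-\kappa)\big)=\ell(Z_k)+\sum_{l\le0}(-1)^l\,
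\ell\,\HH^l_E\big((\cZ/F_k)(-\kappa)\big).$$
For $l\le0$ these groups embed in $\HH^l_E((\cK/F_k)(-\kappa))$, since $\cV'/F_k$ is
a sheaf in degree zero. Outside a finite set, the cohomology of $K_0$ consists of
two-dimensional Cohen-Macaulay sheaves in degrees $0$ and $-1$. By duality and Serre
vanishing, for $l\le0$ and $s\ll0$ the group $\HH^l_E(K_0(s))$ is then dual to the
sections of a fixed sheaf with finite support. Its length is thus bounded when $s$
is bounded above. Since $\cK$ is built from $p^{r+1}$ copies of $K_0$, the last sum
is $O(p^{r+1})$. With \eqref{koszul} we obtain
\begin{equation}\label{lower}
\ell(Z_k)\ge\sum_{j>k}\big(q(W_j(j-\kappa))-d_j\big)-O(p^{r+1}).
\end{equation}

\emph{Step 3. An upper bound for $\ell(Z_k)$.} The residue pairing makes
$H^2_\m(\Lambda')$ the Matlis dual of $\Lambda'$, and the $\partial_i$ are skew-adjoint
for it. The dual of $H^2_\m(\Lambda'/P'_{k-p})$ is the annihilator of $P'_{k-p}$,
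which is $P'_{\kappa-k-1}$. Let $J\subset\Lambda'$ be the orthogonal of $Z$. It is an
ideal, stable under the operators $x_l\partial_i$ with $i,l<N$, and
$$\ell(Z_k)=\ell\big(P'_{\kappa-k-1}/J\cap P'_{\kappa-k-1}\big).$$
We claim that $J\supset H^0(\cV'(C_2))$ for some constant $C_2$.

Choose $C$ such that $\cG'$ is generated over $\xi_1,\dots,\xi_{r+1}$ in degrees
$\le C$. Consider a degree $j$ with $|j-\kappa|=O(1)$. Only the copies of $K_0$ with
all $p-b_i=O(1)$ contribute to $\gr_j\cK$. So for a fixed large $n$, the natural map
$$K(\xi_1^n,\dots,\xi_{r+1}^n;\cG')_{j-(r+1)(p-n)}\longrightarrow
K(\xi_1^p,\dots,\xi_{r+1}^p;\cG')_j$$
is a quasi-isomorphism. Thus the complexes $\gr_j\cK(-\kappa)$ with $j\ge\kappa-C$
are either exact or reductions of finitely many fixed complexes. On $U$ they have
no cohomology in degree zero. Hence their groups $\HH^0$ have total length at most
some constant $C_1$, and
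$$J\supset\m^{C_1}P'_C.$$

Now take $C_2\ge s_0$ large. Then $H^0(F_C\cH'(C_2))$ maps into $\m^{C_1}P'_C$. By
Serre vanishing it generates $H^0(\cH'(C_2))$ under the operators $x_l\partial_i$.
The map $H^0(\cH'(C_2))\to H^0(\cV'(C_2))$ is onto: up to a sheaf with finite
support, the kernel of $\cH'\to\cV'$ is a quotient of $\cH'(p)^{r+1}$, so its twist
by $C_2$ has no $H^1$. This proves the claim. Since $\cV'$ has no sections supported
on $E$, it follows that
\begin{equation}\label{upper}
\ell(Z_k)\le q\big(F_{\kappa-k-1}\cV'(C_2)\big)
=\sum_{i<\kappa-k}\big(q(L\otimes T^i\cN(i+C_2))-d_i\big).
\end{equation}

\emph{Step 4. Comparison.} For $i=\kappa-j$, multiplication gives
$T^{j-p}\cN=(T^i\cN)^*\otimes(\det\cN)^{p-1}$. So $W_j(j-\kappa)$ is the dual of
$L\otimes T^i\cN(i+C_2)$, up to a fixed line bundle. As $\operatorname{ch}_2$ is
invariant under duality, their values of $q$ differ by $O(p^r)$. Hence
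\eqref{lower} and \eqref{upper} give
$$\sum_{j>k}d_j\ge\sum_{i<\kappa-k}d_i-O(p^{r+1}).$$
We sum over $0\le k<\kappa$. Since $d_j=0$ for $j>\kappa+O(1)$ and
$\sum|d_j|=O(p^{r+2})$, we get $\sum(2j-\kappa)d_j\ge-O(p^{r+2})$. Finally,
$\kappa=(r+1)p-r$.
\end{proof}

\section{The Geometric Genus}

In characteristic zero, let $Q(x)=q(\omega_Y(-\lfloor xD\rfloor))$ for
$x\in\mathbb R$. For $x\ge0$, let $Q_d(x)$ be the colength of
$H^0(\omega_{Y_d}(-\lfloor xD\rfloor))$ in $\omega_{X_d}$. The functions $Q_d$ are
nondecreasing, and
$$Q_3(0)=p_g(X),\qquad Q_2(0)=p_g(X_2),\qquad Q_1(0)=\delta,$$
where $\delta=\delta(X_1)$. By Kawamata-Viehweg vanishing and adjunction, for $x\ge0$
we have $Q(x)=Q_3(x)$ and $Q_d(x+1)-Q_d(x)=Q_{d-1}(x)$, with $Q_0=m_0$. Since $q$ is
polynomial in the twist, for $0\le a<1$ and all $i\in\mathbb Z$,
\begin{equation}\label{poly}
Q(a+i)=R_a(i):=Q_3(a)+i\,Q_2(a)+\binom i2Q_1(a)+\binom i3m_0.
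\end{equation}
If the branches of $X_1$ have multiplicities $n_1,\dots,n_\beta$, then
$Q_1(a)=\delta+\sum\lfloor an_l\rfloor$ and $m_1=2\delta+m_0-\beta$. So, for almost
all $a\in[0,1]$,
\begin{equation}\label{curve}
Q_1(a)+Q_1(1-a)=m_1.
\end{equation}

The next lemma is the analogue of the Frobenius count for hypersurfaces in
\cite{LYZ}.

\begin{lem}\label{frobenius}
For fixed $c\in\mathbb R$,
$$q\big(\cV(-\lfloor cp\rfloor)\big)=p^N\,\EE\,Q(\rho_N-c)+O(p^{N-1}).$$
\end{lem}

\begin{proof}
Put $n=\lfloor cp\rfloor$. Every element of $\Lambda$ is uniquely
$\sum x^\beta g_\beta^p$, with $g_\beta\in\OO_X$ and $0\le\beta_i<p$. Let $\Phi$ be the
map which takes the coefficient $g_\beta$ for $\beta=(p-1,\dots,p-1)$. Then
$\Phi\partial_i=0$, and $g\omega\mapsto\Phi(gu)\omega$ is the Cartier operator of $X$.

The sheaf $\cV(-n)$ is stable under the $x_i\partial_i$, so it is the direct sum of
its components. Hence
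$$q(\cV(-n))=\sum_{0\le\gamma_i<p}q\big(\Phi(x^\gamma\cV(-n))\big).$$
Integration by parts gives $\Phi(x^\gamma\cV(-n))=\Phi(\cF(|\gamma|-n)u)$. Indeed, the
sections $\partial^\alpha(x^\gamma\OO_B(|\alpha|-n))$ lie in $\OO_B(|\gamma|-n)$. They
generate it, as one sees in the chart $t=x_1$ by taking
$\alpha=(0,\gamma_2,\dots,\gamma_N)$.

Let $j=|\gamma|-n$ and $G=(A-jD)/p$. Following \cite[\S3]{Hara}, we show that the
Cartier operator $\nu_*\omega_Y(pG)\to\nu_*\omega_Y(\lceil G\rceil)$ is onto. The de
Rham complex $\Omega^\bullet(pG)$ has cohomology sheaves $\Omega^i(\lceil G\rceil)$.
Since $R^3\nu_*=0$, it is enough that
$$R^1\nu_*\Omega^2(pG)=R^2\nu_*\Omega^1(pG)=R^2\nu_*\Omega^2(\lceil G\rceil)=0.$$
The first two sheaves vanish by the choice of $A$. The third vanishes in
characteristic zero by \cite[Corollary 3.8]{Hara}, which gives
$R^l\nu_*\Omega^i(\lceil G\rceil)=0$ when $i+l>3$ and $G$ is $\nu$-ample. Only finitely
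many divisors $\lceil G\rceil$ occur modulo $D$, so it also vanishes for $p\gg0$.

Finally, $\lceil G\rceil=-\lfloor jD/p\rfloor$ except for $O(1)$ classes of $j$ modulo
$p$, and $\omega_Y(\lceil G\rceil)$ has no higher direct images under $\nu$. So the sum
above is a Riemann sum for $Q(\rho_N-c)$.
\end{proof}

\begin{teo}\label{main}
Let $(X,0)$ be an ICIS of dimension three and codimension $r$. Then
$$24\,p_g(X)+12\,p_g(X_2)\le\frac{3r}{r+2}\,m_3-m_2.$$
Equality holds if $X$ is defined by $r$ forms of the same degree. If the embedding
is minimal and $r\ge2$, then \eqref{B} also holds.
\end{teo}

\begin{proof}
Let $0\le\epsilon\le1$ and $c=(1+\epsilon)(r+1)/2$. We have
$q(\cV(-\lfloor cp\rfloor))=\sum_kq(\cE_k(k-\lfloor cp\rfloor))$. By
\eqref{difference}, \eqref{RRT} and the first part of Proposition \ref{moment},
$$q\big(\cV(-\lfloor cp\rfloor)\big)-\sum_kq\big(\cE_k(-\lfloor\epsilon k\rfloor)\big)
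=\Theta p^N-\sum_k\big((1+\epsilon)k-cp\big)d_k+O(p^{N-1}),$$
where
$$\Theta=-\frac12\int_{[0,1]^r}\int_{-\epsilon|a|}^{|a|-c}
\Big(sh+\sum_ia_iz_i\Big)^2ds\,da.$$
By the second part of Proposition \ref{moment}, the right hand side is at most
$\Theta p^N+O(p^{N-1})$.

The integrals of $a_i^2$ and of $a_ia_j$, $i\ne j$, against the weight
$(r+1)/2-|a|$ on the cube are $1/12$ and $1/24$. With \eqref{roots}, this gives
$$\Theta=-\frac{1+\epsilon}{24}\,m_2
+\frac{e_1}2\,\EE\big(\rho_r(\rho_r-c)^2-\epsilon^2\rho_r^3\big)
+\frac{m_0}6\,\EE\big((\rho_r-c)^3+\epsilon^3\rho_r^3\big).$$
We apply Proposition \ref{pieces} and Lemma \ref{frobenius}, and let $p\to\infty$ and
$\eta\to0$. We obtain
\begin{align}\label{master}
\EE\,Q(\rho_N-c)\le{}&\frac{r\,m_3}{8(r+2)}-\frac{1+\epsilon+3r\epsilon}{24}\,m_2
+\frac{e_1}2\,\EE\rho_r(\rho_r-c)^2\\
&+\frac{m_0}6\,\EE(\rho_r-c)^3+\frac{\epsilon^2m_1}2\,\EE\rho_{r+1}^2
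+\frac{\epsilon^3m_0}6\,\EE\rho_r^3.\nonumber
\end{align}

The Fourier transform of the law of $\rho_N$ vanishes to order $N\ge4$ at the nonzero
integers. So the first three moments of $\rho_N$ do not change if we condition on
its fractional part. Its variance is $N/12$ and its law is symmetric. By
\eqref{poly}, with $w=N/2-c$,
\begin{equation}\label{left}
\EE\,Q(\rho_N-c)=\int_0^1\Big(R_a(w-a)+\frac N{24}R_a''(w-a)\Big)da,
\end{equation}
where $R_a''(i)=Q_1(a)+(i-1)m_0$.

We first take $\epsilon=0$, so that $w=1$. By \eqref{curve}, the value of
\eqref{left} is
$$\int_0^1\big(Q_3(a)+(1-a)Q_2(a)\big)da+\frac{r+1}{48}(m_1-m_0).$$
The integral is at least $p_g(X)+p_g(X_2)/2$. We also have
$\EE\rho_r(\rho_r-c)^2=r(r+1)/24$ and $\EE(\rho_r-c)^3=-(r+1)/8$. So the right hand
side of \eqref{master} is
$$\frac{r\,m_3}{8(r+2)}-\frac{m_2}{24}+\frac{r+1}{48}(m_1-m_0).$$
This proves \eqref{A}.

We now take $\epsilon=1/(r+1)$, so that $w=1/2$. The function $Q_2$ increases by
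$\delta\le m_1/2$ on $[0,1]$. Hence
$$\int_0^1\Big(\frac12-a\Big)Q_2(a)\,da\ge-\frac{m_1}{16},\qquad
\int_0^1\Big(\frac12-a\Big)Q_1(a)\,da\le0.$$
With \eqref{curve}, the value of \eqref{left} is at least
$$p_g(X)-\frac{m_1}{16}+\frac{r+4}{48}(m_1-2m_0).$$
Here $\EE\rho_r(\rho_r-c)^2=r(r+8)/24$ and $\EE(\rho_r-c)^3=-(r+4)/4$. So
\eqref{master} gives
$$24p_g(X)\le\frac{3r}{r+2}\,m_3-\frac{4r+2}{r+1}\,m_2
+\Big(\frac{13}2+\frac1{r+1}\Big)m_1+\frac{r^2m_0}{2(r+1)^2}.$$
Since $rm_0\le m_1$, this implies \eqref{B} for $r\ge2$.

Finally, suppose that $X$ is defined by forms of degree $n$. Then
$e_d=n^r(n-1)^d$. The Hilbert series gives $p_g(X_d)=n^r\,\EE\binom Sd$, where $S$ is
the sum of $r$ independent variables, uniform on $\{0,\dots,n-1\}$. The law of $S$ is
symmetric, with mean $r(n-1)/2$ and variance $r(n^2-1)/12$. It follows that both
sides of \eqref{A} are equal to
$$\frac{r(r+1)}2\,n^r(n-1)^2\big(r(n-1)-1\big).\qedhere$$
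\end{proof}

\section{The Bruce-Roberts and Milnor Numbers}

\begin{cor}
Let $(X,0)$ be an ICIS of dimension three and codimension $r$, and let
$f:(\C^N,0)\to(\C,0)$ be such that $\mu^-_{BR}(f,X)<\infty$. Then
$$\mu^-_{BR}(f,X)+\tau(X,0)\ge\frac{r+2}{3r}\big(24\,p_g(X)+12\,p_g(X_2)+m_2\big).$$
Equality holds if $X$ is defined by forms of the same degree and $f$ is a general
linear form.
\end{cor}

\begin{proof}
A general hyperplane section has the least Milnor number among the hypersurface
sections of $X$. So by \eqref{BR} the left hand side is at least $m_3$, with equality
for a general linear form. We apply Theorem \ref{main}.
\end{proof}

Neither \eqref{A} nor \eqref{B} alone gives the corrected Durfee inequality, but
together they do.

\begin{cor}
Let $(X,0)$ be a singular ICIS of dimension three and codimension $r$. Then
$$\mu(X,0)>\frac{8(r+2)}{r}\,p_g(X).$$
\end{cor}

\begin{proof}
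We may assume that the embedding is minimal. Suppose that
$24p_g(X)\ge\frac{3r}{r+2}\mu_3$. We have $\mu_3=m_3-m_2+\mu_1$ and
$\mu_1=m_1-m_0+1>\frac{r-1}{r}m_1$. Then \eqref{A} gives
$$12\,p_g(X_2)<\frac{r-1}{r+2}\,(2m_2-3m_1),$$
so $r\ge2$. Now \eqref{B} gives
$$m_2<\frac{(r+1)(4r+17)}{r^2+7r+4}\,m_1.$$
By Lemma \ref{negative}, $m_2\ge\frac{r+1}2m_1$, so $r\le5$. Combining the two
inequalities,
\begin{equation}\label{small}
m_1>\frac{12(r^2+7r+4)}{(r-1)(5r+11)}\,p_g(X_2).
\end{equation}
For $r=2,3,4,5$ the coefficient is $88/7$, $102/13$, $192/31$ and $16/3$,
respectively.

Put $g=\delta-m_0+1$. On $Y_2$ we have
$\delta=Q_2(1)-Q_2(0)=\chi(\omega_{Y_2}|_D)=m_0-\chi(\OO_D)$. Hence
$p_g(X_2)\ge h^1(\OO_D)\ge g$. Comparing $\OO_{X_1}$ with its normalization modulo
$\m^2$ gives $\delta\ge2m_0-r-2$. So $g\ge m_0-r-1\ge2^r-r-1$, and
$$m_1\le2\delta+m_0-1=2g+3(m_0-1)\le\min\Big\{5g+3r,\ 2g+\frac{3m_1}r\Big\}.$$
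For $r=2,3,4,5$ this bounds $m_1/g$ by $11$, $29/4$, $67/11$ and $5$, respectively.
Each case contradicts \eqref{small}.
\end{proof}

We have not determined all the cases of equality in Theorem \ref{main}. In view of
the equality criterion for hypersurfaces in \cite[Theorem 1]{LYZ}, we expect the
following.

\begin{conj}
Let $(X,0)$ be a singular ICIS of dimension three and embedding codimension $r$.
Equality holds in \eqref{A} only if the projectivized tangent cone of $X$ is a
smooth complete intersection of $r$ hypersurfaces of the same degree.
\end{conj}

\end{document}
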